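# A Jakobson–Rees theorem for transcendental meromorphic functions, and a phase transition at order two

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Misiurewicz meromorphic function with finitely many singular values and order less than two is, in every nondegenerate family, a Lebesgue density point of ergodic Collet–Eckmann maps with an absolutely continuous invariant probability. In particular, the bifurcation locus of $\lambda\tan z$ has positive area. The bound on the order is sharp: a Misiurewicz Nevanlinna function with $N$ tracts is a density point of ergodic maps in such a family if and only if $N\le3$. For $N\ge5$ it is a density point of hyperbolic maps.

## 1. Introduction

### Previous results

A *Nevanlinna function* is a meromorphic function whose Schwarzian derivative is a nonzero polynomial, say of degree $N-2$. It has order $N/2$, no critical points, and $N$ logarithmic tracts. These functions form a complex manifold $\mathcal N_N$ of dimension $N+2$. Throughout, "ergodic" refers to Lebesgue measure on the sphere.

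Keen and Kotus [KK] proved ergodicity when all asymptotic values accumulate on compact repellers. Chen, Jiang and Keen [CJK1] allowed some, but not all, of them to be prepoles. In [CJK2] they proved non-ergodicity when all are prepoles, and left open the case of infinite singular orbits with unbounded accumulation sets. Finite absolutely continuous invariant measures were studied in [KS, D1, MU], again for non-recurrent singular orbits. None of these results says whether ergodic maps occur with positive probability.

For interval maps and rational maps they do, by the theorems of Jakobson [J] and Rees [R]; see also [BC, A]. Thunberg [T] treated real maps with a flat critical point $\exp(-|x|^{-\alpha})$, for $\alpha<1/8$.

The known transcendental density theorems point the other way. Misiurewicz exponential maps are density points of *hyperbolic* maps (Dobbs [D2]). So are Misiurewicz maps of finite type whose Julia set has zero area (Aspenberg and Cui [AC]). Non-hyperbolic parameter sets of positive measure are known when the singular values escape, for instance in the sine family (Qiu; see [AC, §1]). To my knowledge, no Jakobson–Rees theorem has been proved for transcendental functions.

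### Results

Let $f$ be a transcendental meromorphic function whose set $S$ of singular values is finite. Let $P$ be the closure of the forward orbit of $S$. We call $f$ **Misiurewicz** if $P$ is a compact subset of $\mathbb C$ and $|(f^n)'|\ge2$ on $P$ for some $n$.

A **natural family** through $f=f_0$ is a holomorphic family $f_\lambda=\Phi_\lambda\circ f\circ\Psi_\lambda^{-1}$. Here $\Phi_\lambda,\Psi_\lambda$ are holomorphic motions of $\widehat{\mathbb C}$ with $\Psi_\lambda(\infty)=\infty$, and $\lambda$ lies near $0$ in a finite-dimensional complex vector space. The singular values are $v(\lambda)=\Phi_\lambda(v)$, $v\in S$.

The expanding set $P$ moves holomorphically. Let $\pi_v(\lambda)$ be the continuation of the point $v\in P$. The family is **nondegenerate** if none of the functions $u_v(\lambda)=v(\lambda)-\pi_v(\lambda)$ vanishes identically. If $P$ is finite, the full parameter space of $f$ is nondegenerate (Lemma 7).

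Write $|Dg|$ for the spherical norm of the derivative. Call $g$ **stochastic** if:

1. $J(g)=\widehat{\mathbb C}$, and $g$ has an exact (hence mixing and ergodic) invariant probability equivalent to Lebesgue measure;
2. $\liminf\frac1n\log|Dg^n(x)|>0$ for every singular value $x$ (the Collet–Eckmann condition) and for almost every $x$;
3. every singular value has a dense orbit.

Call $g$ **hyperbolic** if every singular value is attracted to an attracting cycle.

**Theorem A.** *Let $f$ be Misiurewicz of order less than $2$. In any nondegenerate natural family through $f$, the parameter $0$ is a Lebesgue density point of stochastic parameters. In a one-parameter family, the proportion of non-stochastic parameters in $\{|\lambda|<r\}$ is $O((\log\frac1r)^{-\gamma})$ for every $\gamma<2/\operatorname{ord}f-1$.*

Both the bound on the order and the exponent are sharp.

**Theorem B.** *Consider a nondegenerate natural family through a Misiurewicz function $f\in\mathcal N_N$.*

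1. *If $N\ge5$, then $0$ is a density point of hyperbolic parameters.*
2. *If $N=4$, the parameters with an attracting cycle have positive lower density at $0$.*
3. *If $N\le4$ and there is one parameter, the proportion of non-ergodic parameters in $\{|\lambda|<r\}$ is $(\log\frac1r)^{1-4/N+o(1)}$.*

**Corollary C.**

1. *Stochastic maps have positive measure in $\mathcal N_2$ and in $\mathcal N_3$.*
2. *Every $\mathcal N_N$ contains Misiurewicz functions with finite $P$ and $N$ distinct asymptotic values. Such a function is a density point of ergodic maps in $\mathcal N_N$ if and only if $N\le3$.*
3. *The bifurcation locus of $\lambda\tan z$ has positive area in every open set that meets it.*

The maps in Corollary C(1) belong to the case left open in [CJK2]. I do not determine whether the density in Theorem B(2) equals one.

The threshold has a simple explanation. In a tract of a function of order $\varrho$, the points mapped $e^{-t}$-close to the asymptotic value have spherical area about $t^{-2/\varrho}$. This is summable in $t$ exactly when $\varrho<2$.

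We use parameter exclusion and bound periods, following Benedicks and Carleson [BC]. Their exponential large deviation estimates are not available with polynomial tails. We replace them by a drift inequality of Foster–Lyapunov type (Lemma 6), which drives the proofs of both theorems.

## 2. Geometry of the family

Until §7 there is one parameter, and it is small. We write $d$ for spherical distance, $B(x,r)$ for spherical discs and $D(x,r)$ for Euclidean discs. Derivatives are measured spherically on the dynamical sphere, and in the Euclidean metric in the variables $\lambda,w$. Constants implied by $\lesssim$ and $\asymp$ depend only on the family and on fixed exponents.

Fix a small $r_0$ such that the discs $D(v,4r_0)$, $v\in S$, are disjoint. We may assume
$$\Phi_\lambda(w)=w+\sum_v\chi_v(w)(v(\lambda)-v),\tag{1}$$
where $\chi_v$ is smooth, supported in $D(v,4r_0)$, and equal to $1$ on $D(v,2r_0)$. Indeed, this map and the original one differ by an isotopy relative to $S$, which lifts through $f$. The new $\Psi_\lambda$ is holomorphic in $\lambda$ by the implicit function theorem.

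By the $\lambda$-lemma [MSS], $|\partial_\lambda\Psi_\lambda|\lesssim1$, and the maps $\Psi_\lambda^{\pm1}$ are uniformly Hölder with exponent as close to $1$ as we wish.

A component of $f_\lambda^{-1}(D(v(\lambda),r_0))$ is *singular* if $f_\lambda$ is not injective on it. It is then either a tract, or it contains exactly one preimage of $v(\lambda)$, which is a critical point. Put
$$\Sigma=\operatorname{Crit}(f)\cup\{\infty\},\qquad X_\delta=\{x:d(x,\Sigma)\ge\delta\},\qquad \delta_0=\tfrac12d(P,\Sigma)>0,$$
and write $b(\lambda)=\Psi_\lambda(b)$ for $b\in\Sigma$, and $\Sigma_\lambda=\Psi_\lambda(\Sigma)$.

Call $V\subset\mathbb C$ *simple for $\lambda$* if $f_\lambda$ is injective on $V$ and $\Phi_\lambda^{-1}f_\lambda(V)$ has diameter at most $r_0$. Let $\rho_\lambda(x)$ be the largest $r\in[0,r_0]$ such that $B(x,r)$ is simple. Then $\rho_\lambda(x)\le d(x,\Sigma_\lambda)$, and $\rho_\lambda>0$ off $\Sigma_\lambda$. Put $\ell_\lambda(x)=\rho_\lambda(x)|Df_\lambda(x)|$.

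**Lemma 1.** *The function $\rho_\lambda(x)$ is Lipschitz in $(\lambda,x)$. For $x\notin\Sigma_\lambda$:*

(a) *$d(f_\lambda(x),\Phi_\lambda(S))\lesssim\ell_\lambda(x)\lesssim1$. If $\ell_\lambda(x)$ is below a fixed constant, then $x$ lies in a singular component.*

(b) *If $d(x,y)+|\lambda-\mu|\le c\rho_\lambda(x)$, with $c$ a small constant, then $|Df_\mu(y)|\asymp|Df_\lambda(x)|$.*

(c) *$|\partial_\lambda f_\lambda(x)|\lesssim1+|Df_\lambda(x)|$. If $f_\lambda(x)\in D(v(\lambda),r_0)$, then $|\partial_\lambda(f_\lambda(x)-v(\lambda))|\lesssim|Df_\lambda(x)|$.*

*Proof.* The homeomorphism $\Psi_\mu\Psi_\lambda^{-1}$ moves points by $O(|\lambda-\mu|)$ and sends sets simple for $\lambda$ to sets simple for $\mu$. This gives the Lipschitz property.

(a) The upper bound is Schwarz's lemma. Suppose the inverse branch sending $f_\lambda(x)$ to $x$ extends to $B(f_\lambda(x),r)$, with $r\le r_0/4$. Its image is simple. It also omits one of two fixed discs whose $f$-images are far apart. So Koebe's theorem gives $\ell_\lambda(x)\gtrsim r$. Both remaining claims follow.

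(b) Write $\rho=\rho_\lambda(x)$. The disc $B(x,\rho/2)$ is simple for $\mu$. The set $f_\mu(B(x,\rho/4))$ is the image under $\Phi_\mu\Phi_\lambda^{-1}f_\lambda$ of a set between $B(x,\rho/8)$ and $B(x,\rho/2)$. The maps (1) are uniformly bi-Lipschitz, so its diameter is $\asymp\ell_\lambda(x)$. Apply Koebe's theorem.

(c) Differentiate $f_\lambda(\Psi_\lambda z)=\Phi_\lambda(f(z))$ in $\lambda$. ∎

### The weight

Put $\omega_\infty=1$, and $\omega_b=(1+|b|)^{-3}$ for critical points $b$. These weights are summable if $\operatorname{ord}f<2$, since critical points lie in $f^{-1}(S)$. They are trivially summable for Nevanlinna functions. For a fixed $\beta\in[1,2)$ define
$$W_\lambda(x)=\sum_{b\in\Sigma}\omega_b\,d(x,b(\lambda))^{-\beta}\gtrsim1 .$$
Since $\Sigma$ accumulates only at $\infty$,
$$\inf\{W_\lambda(x):x\notin X_\delta,\ |\lambda|\le\delta\}\to\infty\quad\text{as }\delta\to0.\tag{2}$$

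**Lemma 2.** *If $1<q<2/\operatorname{ord}f$, then $\beta$ can be chosen so that $(\log^+1/\ell_\lambda(x))^q\lesssim W_\lambda(x)$.*

*Proof.* Choose $t>\operatorname{ord}f$ and $\beta\in(1,2)$ with $tq<\beta$. We may assume that $\ell_\lambda(x)$ is small. Then $z=\Psi_\lambda^{-1}(x)$ lies in a singular component $U$ of $f$ over some $v$, and $|f(z)-v|\lesssim\ell_\lambda(x)$.

There are $O(R^t)$ preimages of $v$ of modulus at most $R$. So there is $R\in[|z|+2,2|z|+4]$ such that the circle $|\zeta|=R$ has distance $\gtrsim1/R$ from all preimages of $v$. The Poisson–Jensen formula gives $\log1/|f-v|\lesssim R^t$ on this circle.

If $U\cap D(0,R)$ contains no critical point, the maximum principle gives the same bound at $z$. Otherwise it contains one critical point $b$, of local degree $k\lesssim R^t$. Apply the maximum principle to the harmonic function $\log(r_0/|f(\zeta)-v|)-k\log(2R/|\zeta-b|)$. This gives
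$$\log\frac1{|f(z)-v|}\lesssim R^t\Big(1+\log\frac{2R}{|z-b|}\Big).$$

Put $s=d(x,b(\lambda))$. By Hölder continuity, $R\lesssim d(x,\infty)^{-K}$ and $|z-b|\gtrsim s^K$, with $K$ close to $1$. If there is no $b$, or if $s\ge R^{-10}$, the $q$-th power of our bound is $\lesssim(R^t\log R)^q\lesssim d(x,\infty)^{-\beta}$. If $s<R^{-10}$, it is
$$\lesssim R^2(\log1/s)^q\le R^{-3}s^{-1/2}(\log 1/s)^q\lesssim\omega_bs^{-\beta}.\qquad∎$$

To a disc with centre $x$ and radius $\eta\lesssim1$ we assign the quantity
$$Z_\lambda(x,\eta)=\Big(1+\frac{\rho_\lambda(x)}\eta\Big)^2\sum_b\omega_b\big(\eta+d(x,b(\lambda))\big)^{-\beta}.$$
The following properties come directly from the Lipschitz property, from $\rho_\lambda(x)\le d(x,b(\lambda))$, and from $\beta<2$.

* **(Z1)** $Z_\mu(y,\eta)\asymp Z_\lambda(x,\eta)$ if $d(x,y)+|\lambda-\mu|\lesssim\eta$.
* **(Z2)** $Z_\lambda(x,\eta)\le Z_\lambda(x,\theta\eta)\le\theta^{-2}Z_\lambda(x,\eta)$ for $0<\theta\le1$.
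* **(Z3)** $Z_\lambda(x,\eta)\lesssim\eta^{-2}(\eta+\rho_\lambda(x))^{2-\beta}$.
* **(Z4)** $Z_\lambda(x,\theta\rho_\lambda(x))\asymp\theta^{-2}W_\lambda(x)$ for $0<\theta\le1$.

### Expansion

We have $J(f)=\widehat{\mathbb C}$. Indeed, $f$ has no wandering or Baker domains [B]. An attracting or parabolic basin would contain a singular value, whereas $P\subset J(f)$. A rotation domain would have its boundary in $P$, and invariant curves near that boundary would be uniformly stretched.

Since $\infty$ is not a singular value, $f_\lambda$ has infinitely many poles, so prepoles are dense in its Julia set [B]. Suppose $g=f_\lambda$ has $J(g)=\widehat{\mathbb C}$. A finite net of prepoles then gives the following property.

**(Covering)** For each $c>0$ there are $i_0$, $c'>0$ and finitely many closed discs $V$ such that every disc of radius $c$ contains one of them. For each $V$, some iterate $g^i$ with $i\le i_0$ is defined near $V$ and satisfies $g^i(V)\supset B(\infty,c')$.

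By Picard's theorem, one further iterate covers all but at most two points.

**Lemma 3.** (a) *If $n\ge1$ and $d(f^n(x),P)\ge\delta_0$, then $|Df^n(x)|\gtrsim1/\rho_0(x)$.*

(b) *For fixed $\delta$, $\inf\{|Df^n(x)|:x,\dots,f^{n-1}(x)\in X_\delta\}\to\infty$ as $n\to\infty$.*

*Proof.* (a) All inverse branches of iterates exist on $B(f^n(x),\delta_0)$ and omit $P\cup\{\infty\}$, which has at least three points. By Montel's theorem, a concentric disc of definite radius has uniformly small pullbacks. Its pullback to $x$ is therefore simple, and Koebe's theorem applies.

(b) Suppose the whole orbit of $x$ lies in $X_\delta$. We claim $\sup_n|Df^n(x)|=\infty$. If the orbit converges to $P$, this follows from expansion near $P$. Otherwise discs of a fixed radius pull back univalently to $x$ from infinitely many times. Bounded derivatives would then give a disc about $x$ without prepoles, which is impossible.

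By compactness, every sufficiently long orbit segment in $X_\delta$ has an initial piece of bounded length with derivative at least $2$. Concatenate these pieces, using that $|Df|$ is bounded below on $X_\delta$. ∎

## 3. Cells and the drift inequality

Let $\kappa_v\ge1$ be the order of vanishing of $u_v$ at $0$. Tile a punctured neighbourhood of $0$ by half-open dyadic squares $Q_0$ whose side $|Q_0|$ is comparable to a small fixed multiple of their distance from $0$.

Fix such a square, with centre $\lambda_*$, and put $M=\log1/|\lambda_*|$ and $s_v=u_v'(\lambda_*)$. We arrange that $|Q_0|\le e^{-M}/10$ and that $|u_v'/s_v-1|\le1/100$ on $D(\lambda_*,2|Q_0|)$. Then
$$|Q_0|\asymp e^{-M},\qquad |s_v|\lesssim1,\qquad |s_v||Q_0|\asymp|u_v|\asymp e^{-\kappa_vM}.$$

Constants are chosen in this order: first $c_1,C_1,r_1,C_0$; then $\varepsilon$; then $\delta$; then $m_\delta,\varepsilon_\delta$. Finally $M$ is taken large. Implied constants never depend on $\delta$ or $M$. Constants depending on $\delta$ are written $C_\delta,c_\delta$.

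The *slope* of a holomorphic map $H(\lambda,w)$ is $\operatorname{sl}H=\partial_\lambda H/\partial_wH$.

A **chart** for $v$ at scale $r$, over a parameter disc $\Lambda$, is a map $H(\lambda,w)=f_\lambda^m(v(\lambda)+w)$ defined on $\Lambda\times D(0,r)$ such that:

* $|\partial_wH|$ varies by at most a factor $2$;
* $\eta_H:=r\sup|\partial_wH|\le1$;
* $|\partial_wf_\lambda^i(v(\lambda)+w)|\ge c_1$ for $0\le i\le m$.

We call $m$ its *time*, and put $Z(H)=\sup_{\lambda\in\Lambda}Z_\lambda(H(\lambda,0),\eta_H)$.

The next construction is standard near Misiurewicz maps; compare [AC, D2].

**Lemma 4 (elementary charts).** *For suitable $c_1,r_1>0$ and all $2|s_v||Q_0|\le r\le r_1$, there is a chart for $v$ at scale $r$ over $D(\lambda_*,2|Q_0|)$ with*
$$m\lesssim\log\tfrac1r,\qquad\eta_H\asymp1,\qquad Z(H)\lesssim1,\qquad\operatorname{sl}H=u_v'(\lambda)+O(r\log\tfrac1r).$$
*The orbits involved stay within $\delta_0$ of $P$ up to time $m$.*

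*Proof.* Put $A_m(\lambda)=|(f_\lambda^m)'(\pi_v(\lambda))|$. These numbers grow exponentially, have bounded successive ratios, and satisfy $|\log A_m(\lambda)-\log A_m(\lambda_*)|\lesssim m|\lambda-\lambda_*|$.

Pull back a small fixed disc along the orbit of $\pi_v(\lambda)$. This shows that $F(\lambda,w)=f_\lambda^m(\pi_v(\lambda)+w)$ is defined, and univalent in $w$, for $|\lambda-\lambda_*|<c/(m+1)$ and $|w|<c/A_m(\lambda_*)$. All intermediate images stay near $P$. On the half-size bidisc, Cauchy's estimate gives $|\partial_\lambda F|\lesssim m+1$.

Take $m$ maximal with $rA_m(\lambda_*)\le c'$, for a small constant $c'$. Then $rA_m(\lambda_*)\asymp1$ and $m\lesssim\log\frac1r\lesssim M$. Since $|u_v|\lesssim r$, the map $H(\lambda,w)=F(\lambda,u_v(\lambda)+w)$ has the stated properties, by Koebe's theorem and (Z3). ∎

Fix $v$, and put
$$G_n(\lambda,w)=f_\lambda^n(v(\lambda)+s_vw),\qquad\xi_n(\lambda)=G_n(\lambda,0).$$
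For a dyadic square $Q\subset Q_0$ with centre $\lambda_Q$, let $\Delta_Q=D(\lambda_Q,2|Q|)\times D(0,2|Q|)$. The pair $(Q,n)$ is **regular of size $\eta$** if $G_n$ is defined on $\Delta_Q$ and satisfies there:

* **(R1)** $\eta\le C_0$ and $C_0^{-1}\eta\le|Q||\partial_wG_n|\le C_0\eta$;
* **(R2)** $|\partial_wG_n|\ge e^{M/2}$ and $|\operatorname{sl}G_n-1|\le1/2$.

Put $x_Q=\xi_n(\lambda_Q)$ and $\eta_Q=|Q||\partial_wG_n(\lambda_Q,0)|$. A regular pair is a **cell** if $|\partial_wG_n|$ varies by at most a factor $2$ on $\Delta_Q$ and
$$\eta_Q\le\varepsilon\rho_{\lambda_Q}(x_Q),\qquad\text{and}\qquad\eta_Q\le\varepsilon_\delta\ \text{ if }x_Q\in X_\delta.\tag{3}$$
For a cell put $\theta_Q=\eta_Q/\rho_{\lambda_Q}(x_Q)$ and
$$Z(Q)=Z_{\lambda_Q}(x_Q,\eta_Q)\asymp\theta_Q^{-2}W_{\lambda_Q}(x_Q).\tag{4}$$

Given a constant $C_*$, call a cell *large* if $Z(Q)\le C_*$. For $M$ large, (2) and (4) bound $\eta_Q$ below on large cells. So for a large cell, $\xi_n(Q)$ contains a disc of definite radius, while $|\xi_n'|\lesssim1/|Q|$.

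**Lemma 5 (subdivision).** *Let $\varepsilon$ be a sufficiently small power of $2$, and let $(Q,n)$ be regular of size $\eta$.*

(a) *On the bidisc of radius $2\varepsilon|Q|$ about any $(\lambda,0)$ with $\lambda\in Q$, the function $|\partial_wG_n|$ varies by at most a factor $2$ and is at most $1/(\varepsilon|Q|)$.*

(b) *For any Borel set $Y$, the proportion of $\lambda\in Q$ with $\xi_n(\lambda)\in Y$ is $\lesssim\eta^{-2}\operatorname{area}Y$.*

(c) *Up to a null set, $Q$ is a disjoint union of cells $(Q',n)$ with $|Q'|\le\varepsilon|Q|$, and*
$$\sum_{Q'}\frac{|Q'|^2}{|Q|^2}Z(Q')\le C\,Z_{\lambda_Q}(\xi_n(\lambda_Q),\eta)+C_\delta.$$

*Proof.* On a bidisc of radius $c|Q|$ about $(\lambda,0)$, the image of $G_n$ has small diameter. Rotate the sphere so that this image lies near $0$. By Cauchy's estimates, both partial derivatives are within one percent of constants on the bidisc of radius $2\varepsilon|Q|$. This gives (a). It also shows that, on each subsquare of side $\varepsilon|Q|$, the map $\xi_n$ multiplies distances by a factor $\asymp\eta/|Q|$. This gives (b).

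The points $b(\lambda)$ move with bounded speed, while $\eta/|Q|\gtrsim e^{M/2}$. So in each such subsquare the set $\{\lambda:d(\xi_n(\lambda),b(\lambda))\le t\}$ has diameter $\lesssim t|Q|/\eta$. Since $\beta<2$, it follows that
$$\frac1{|Q|^2}\int_QW_\lambda(\xi_n(\lambda))\,dA(\lambda)\lesssim\sum_b\omega_b\big(\eta+d(\xi_n(\lambda_Q),b(\lambda_Q))\big)^{-\beta}\le Z_{\lambda_Q}(\xi_n(\lambda_Q),\eta).\tag{5}$$
In particular, $\xi_n(\lambda)\notin\Sigma_\lambda$ for almost every $\lambda$.

Take the maximal dyadic squares $Q'$ of side at most $\varepsilon|Q|$ that satisfy (3). They are cells, and they cover almost all of $Q$. There are three cases.

* If $|Q'|=\varepsilon|Q|$, then $Z(Q')\lesssim Z_{\lambda_Q}(\xi_n(\lambda_Q),\eta)$ by (Z1) and (Z2).
* If the dyadic parent of $Q'$ violates the first condition in (3), then $\rho_{\lambda_{Q'}}(x_{Q'})\lesssim\eta_{Q'}$. Hence $Z(Q')\lesssim W_\lambda(\xi_n(\lambda))$ for all $\lambda\in Q'$.
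* If the parent violates the second condition, then $\eta_{Q'}\gtrsim\varepsilon_\delta$, so $Z(Q')\le C_\delta$.

Summing and using (5) proves (c). ∎

### One step

Let $(Q,n)$ be a cell. Abbreviate $\lambda=\lambda_Q$, $x=x_Q$, $\eta=\eta_Q$, $\theta=\theta_Q$ and $\ell=\ell_\lambda(x)$. We define a later time $n'$ and a size $\eta'$.

* **Free step** ($x\in X_\delta$). Let $m$ be the first $i\ge1$ with $f^i(x)\notin X_\delta$, or $m_\delta$ if that comes earlier. Put $n'=n+m$, $\eta'=\eta|Df^m(x)|$ and $r=1$.
* **Short step** ($x\notin X_\delta$ and $C_1\ell\ge r_1$). Put $n'=n+1$, $\eta'=\theta\ell$ and $r=1$.
* **Bound step** ($x\notin X_\delta$ and $r:=C_1\ell<r_1$). For small $r_1$, Lemma 1(a) places $x$ in a singular component over some $\tilde v\in S$, with $|f_\lambda(x)-\tilde v(\lambda)|\lesssim\ell$. This step requires a chart $H$ for $\tilde v$ at scale $r$ over $D(\lambda,2|Q|)$. If $m$ is its time, put $n'=n+1+m$ and $\eta'=\theta\eta_H$.

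**Lemma 6.** *The map $G_{n'}$ is defined on $\Delta_Q$ and satisfies (R1) with size $\eta'$. In free and short steps, $\eta'\gtrsim\theta$. On $\Delta_Q$,*
$$|\partial_wG_i|\ge c_\delta\,\theta r/|Q|\qquad(n<i\le n'),\tag{6}$$
$$|\operatorname{sl}G_{n'}-\operatorname{sl}G_n|\le\frac{C_\delta}{|\partial_wG_n|}+C\,\frac{|Q|\sup|\operatorname{sl}H|}{\theta r},\tag{7}$$
*where the last term occurs only in bound steps.*

*Fix $\alpha<1$ and $C_2$, and let $\delta$ be small in terms of them. Suppose that $G_{n'}$ satisfies (R2) and, in a bound step, that $Z(H)\le C_2W_\lambda(x)^\alpha$. Then the cells $Q'$ obtained by subdividing $(Q,n')$, called the children of $Q$, satisfy*
$$\sum_{Q'}\frac{|Q'|^2}{|Q|^2}Z(Q')\le\tfrac12Z(Q)+C_\delta.\tag{8}$$

*Proof.* Note that $G_n(\Delta_Q)\subset B(x,10\eta)$. Put $Z'=Z_\lambda(\xi_{n'}(\lambda),\eta')$.

*Free step.* By Lemma 3(b), choose $m_\delta$ so that orbit segments of length $m_\delta$ in $X_\delta$ have derivative at least $1/(\delta\min_{X_\delta}\rho_0)$. The number of iterates is at most $m_\delta$. So for small $\varepsilon_\delta$ and large $M$, compactness gives (R1), (6), (7) and $\eta'\le\delta$.

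If $f^m(x)\notin X_\delta$, then Lemma 3(a) gives $\eta'\gtrsim\theta$, and $\rho_\lambda(\xi_{n'}(\lambda))\lesssim\delta$. Otherwise $m=m_\delta$ and $\eta'\gtrsim\theta/\delta$. In both cases (Z3) gives
$$Z'\lesssim\delta^{2-\beta}\theta^{-2}\lesssim\delta^{2-\beta}Z(Q).$$

*Short step.* Lemma 1(b) applies on $\Delta_Q$, because $|Q|\le\eta\le\varepsilon\rho_\lambda(x)$. Here $\ell\asymp1$ and $|Df_\lambda(x)|\gtrsim1$. So Lemma 1(b) and (c) give (R1), (6) and (7). Also $Z'\lesssim\theta^{-2}\asymp Z(Q)/W_\lambda(x)$.

*Bound step.* By Lemma 1(b) and (c), the function $y(\mu,w)=f_\mu(G_n(\mu,w))-\tilde v(\mu)$ varies by $O(\theta\ell)$ on $\Delta_Q$. So $|y|<r$ if $C_1$ is large, and $G_{n'}(\mu,w)=H(\mu,y(\mu,w))$. The chain rule gives (R1), (6) and
$$\operatorname{sl}G_{n'}-\operatorname{sl}G_n=\frac{\operatorname{sl}H+\partial_\mu(f_\mu-\tilde v(\mu))}{f_\mu'\cdot\partial_wG_n}.$$
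The denominator has modulus $\asymp\theta r/|Q|$, so Lemma 1(c) yields (7). By (Z1), (Z2) and (4),
$$Z'\lesssim\theta^{-2}Z(H)\lesssim C_2W_\lambda(x)^{\alpha-1}Z(Q).$$

In all three cases the constant in (R1) is independent of $\varepsilon$ and $\delta$, so $C_0$ can be fixed first. By (2), $Z'/Z(Q)$ is uniformly small when $\delta$ is small. Lemma 5(c) now gives (8). ∎

### The tree of cells

Let $n_1$ be the time of the elementary chart for $v$ at scale $2|s_v||Q_0|$. On $\Delta_{Q_0}$ we have $|\partial_wG_{n_1}|\asymp e^M$ and $|\operatorname{sl}G_{n_1}-1|\le1/10$. So $(Q_0,n_1)$ is regular of size $1$. Its subdivision gives the cells of *level* $1$. Children of level $k$ cells have level $k+1$. The rules for which cells are continued are given in §4 and §6.

Write $Q_k(\lambda)$ for the level $k$ cell containing $\lambda$, if there is one, and $n_k(\lambda)$ for its time. Then $|Q_k|\le e^{-M-k}$, and the bidiscs $\Delta_{Q_k}$ are nested. Put $Z_k=Z(Q_k)$, with $Z_k=0$ where $Q_k$ is undefined.

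Let $\mathbb P$ be normalized area on $Q_0$, and let $\mathcal F_k$ be generated by the cells of levels at most $k$. If (8) holds for every continued cell, then
$$\mathbb E[Z_{k+1}\mid\mathcal F_k]\le\tfrac12Z_k+C_\delta,\qquad\sup_k\mathbb EZ_k\le C_\delta.\tag{9}$$

## 4. Parameter exclusion

Assume $\operatorname{ord}f<2$. Fix $1<a<q<2/\operatorname{ord}f$, put $\alpha=a/q$, and take $\beta$ from Lemma 2.

We build the trees for all $v\in S$ simultaneously. Let $E_k$ be the set of $\lambda$ such that, for every $v$ and every $1\le j\le k$, the cell $Q_j^v(\lambda)$ exists and
$$Z(Q_j^v(\lambda))\le(M+j)^a.$$
We continue exactly those level $k$ cells $Q$ that meet $E_k$. We prove by induction on $k$ that the step can be made, that (8) holds, and that on $\Delta_Q$
$$|\partial_wG_i|\ge e^{(M+k+1)/2}\quad(n_k<i\le n_{k+1}),\qquad|\operatorname{sl}G_{n_{k+1}}-\operatorname{sl}G_{n_k}|\le e^{-(M+k)/3}.\tag{10}$$

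Let $\lambda_0\in Q\cap E_k$, and write $W=W_{\lambda_Q}(x_Q)$. By (4) and Lemma 2,
$$\theta^{-2}\lesssim(M+k)^a,\qquad\log\tfrac1r\lesssim W^{1/q}\lesssim(M+k)^\alpha.\tag{11}$$

For a bound step we must supply a chart for $\tilde v$. Put $r'=r/|s_{\tilde v}|\gtrsim r$. By (11), $r'$ is much larger than $e^{-M-k}$.

If $r'>\varepsilon|Q_0|$, use an elementary chart. When $r'<2|Q_0|$, restrict the one at scale $2|s_{\tilde v}||Q_0|$. Then $Z(H)\lesssim1$ and $|\operatorname{sl}H|\lesssim1$.

Otherwise let $\tilde Q_j$, $\tilde n_j$ be the cells and times of $\tilde v$ at $\lambda_0$, with $\tilde Q_0=Q_0$. There is $0\le j<k$ with
$$\varepsilon|\tilde Q_{j+1}|<r'\le\varepsilon|\tilde Q_j|.$$
On $D(\lambda_0,r')\times D(0,r)$ set
$$H(\lambda,w)=G^{\tilde v}_{\tilde n_{j+1}}(\lambda,w/s_{\tilde v}).\tag{12}$$
This is a chart, by Lemma 5(a) for the regular pair $(\tilde Q_j,\tilde n_{j+1})$. The bound on intermediate derivatives comes from Lemma 4 and from (10) at earlier levels. Its parameter disc contains $D(\lambda_Q,2|Q|)$, and $|\operatorname{sl}H|\le2|s_{\tilde v}|\lesssim1$.

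We have $\eta_{\tilde Q_{j+1}}\lesssim\eta_H$. For $\lambda\in D(\lambda_0,r')$, the point $(\lambda,H(\lambda,0))$ is within $O(\eta_H)$ of $(\lambda_{\tilde Q_{j+1}},x_{\tilde Q_{j+1}})$. Moreover $e^{-M-j}\ge|\tilde Q_j|\gtrsim r$. Therefore (Z1), (Z2) and Lemma 2 give
$$Z(H)\lesssim Z(\tilde Q_{j+1})\le(M+j+1)^a\lesssim(\log\tfrac1r)^a\lesssim W^\alpha.\tag{13}$$
The constants do not depend on $\delta$ or $M$. This fixes $C_2$, and then $\delta$.

For every type of step, (10) now follows from (6), (7), (11), the bound $|Q|\le e^{-M-k}$, and the inductive bound $|\partial_wG_{n_k}|\ge e^{(M+k)/2}$. The slope increments have small sum, so (R2) holds. Hence (8) holds, and the induction is complete.

Put $E=\bigcap_kE_k$. By (9) and Markov's inequality,
$$\mathbb P(Q_0\setminus E)\le C_\delta\sum_{k\ge1}(M+k)^{-a}\le C_\delta M^{1-a}.\tag{14}$$

## 5. Almost every remaining parameter is stochastic

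### A law of large numbers

Fix $\gamma$ with $\max(1/q,1/2)<\gamma<1$. By (9) and Jensen's inequality,
$$\mathbb E[Z_{k+1}^\gamma\mid\mathcal F_k]\le2^{-\gamma}Z_k^\gamma+C_\delta.$$
The martingale differences $Z_{k+1}^\gamma-\mathbb E[Z_{k+1}^\gamma\mid\mathcal F_k]$ are bounded in $L^{1/\gamma}$. Martingale differences bounded in $L^s$, $1<s\le2$, have averages tending to zero almost surely [HH, Theorem 2.18]. Hence, almost surely,
$$\limsup_{k\to\infty}\frac1k\sum_{j\le k}Z_j^\gamma\le C_\delta.\tag{15}$$
Thus, for a suitable $C_*$ independent of $M$, almost every $\lambda\in E$ lies in large cells at a set of levels of lower density at least $1/2$.

Fix $\lambda\in E$ satisfying (15) for every $v$, and write $g=f_\lambda$. In the rest of this section, $O(\cdot)$ may depend on $\lambda$ and on the orbit considered.

### The Collet–Eckmann condition

Let $\nu(k)=\max_vn_k^v(\lambda)$, with $\nu(0)=0$, and let $\varphi_k=Z_k^{1/q}$. In (12), the dyadic square $Q$ meets the larger dyadic square $\tilde Q_j$, so $Q\subset\tilde Q_j$. The time of that chart is therefore $n_{j+1}^{\tilde v}(\lambda)$, and $j+1\le\min(k,C\varphi_k)$. Thus for every kind of step,
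$$n_{k+1}-n_k\le C_\delta\varphi_k+\nu\big(\min(k,\lfloor C\varphi_k\rfloor)\big).$$

Since $q\gamma>1$, (15) gives $\sum_{j\le k}\varphi_j=O(k)$. It also gives an $L$ such that $C\sum_{j\le k}\varphi_j1_{\{\varphi_j>L\}}\le k/2$ for all $k$ and $v$. Put $K_k=\max_{1\le i\le k}\nu(i)/i$. Summing the last display gives
$$\nu(k+1)\le O(k)+k\,\nu(\lfloor CL\rfloor)+\tfrac12kK_k.$$
So $K_k$ is bounded, that is, $\nu(k)=O(k)$.

By (10), every singular value has positive lower Lyapunov exponent. We also record that $|\xi_{n_k}'(\lambda)|\to\infty$.

### Typical orbits

Repeat the construction with $\lambda$ frozen. Use squares in the dynamical $\zeta$-plane and the maps $G_n(\zeta,w)=g^n(\zeta+w)$.

The slope is now identically $1$. The lower bound $e^{M/2}$ in (R2) served only to control the variation of the parameter, and we drop it. Any sufficiently small square about a point outside $\Sigma_\lambda$ is a cell with $n=0$.

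Since $\lambda\in E$, Lemma 4 and (12), with $\lambda_0=\lambda$, supply charts at *all* scales. They satisfy $Z(H)\lesssim W^\alpha$, by (13). Their times are $O(\log\frac1r)$, because $\nu(k)=O(k)$. So every cell can be continued, and (8) and (15) hold.

For almost every $\zeta$ we obtain $n_{k+1}-n_k=O(\varphi_k)$, and so $n_k=O(k)$. By (15), $\theta^{-1}$ grows at most polynomially in $k$, and $\log\frac1r\lesssim\varphi_k=o(k)$. By (6),
$$|Dg^i(\zeta)|\ge e^{k-o(k)}\qquad(n_k<i\le n_{k+1}).$$
So almost every point has positive lower Lyapunov exponent. In particular $J(g)=\widehat{\mathbb C}$, and the covering property applies to $g$.

### The invariant density

Let $\mathcal L\phi(y)=\sum_{g(x)=y}\phi(x)|Dg(x)|^{-2}$, and put
$$\psi=\liminf_{n\to\infty}\frac1n\sum_{i<n}\mathcal L^i1.$$
By Fatou's lemma, $\psi$ is integrable and $\mathcal L\psi\le\psi$. Since $\mathcal L$ preserves integrals, $\mathcal L\psi=\psi$ almost everywhere.

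Fix one starting square. Almost every point of it lies in large cells at a set of *times* of positive lower density. By Fatou's lemma, the areas of the large cells with time less than $n$ sum to at least $cn$, for all large $n$.

For a large cell $(Q,j)$, the covering property gives $i\le i_0$ with $\mathcal L^{j+i}1_Q\ge c|Q|^2$ on $B(\infty,c')$. Cells with the same time are disjoint. Summing over the cells shows that $\psi$ is bounded below on $B(\infty,c')$. By Picard's theorem and $\psi=\mathcal L\psi$, we get $\psi>0$ almost everywhere. Normalizing gives an invariant probability $\mathfrak m$ equivalent to area.

### Exactness

Let $A$ have positive area. Choose a density point of $A$ that lies in infinitely many large cells $(Q_k,n_k)$. Along a subsequence, the sets $g^{n_k}(Q_k)$ contain a fixed disc $B$, and $\operatorname{area}(B\setminus g^{n_k}(A))\to0$.

Some iterate of $B$ covers all but two points of the sphere. Hence $\limsup_n\mathfrak m(g^n(A))=1$. If $A$ lies in the tail $\sigma$-algebra, then $\mathfrak m(A)\ge\mathfrak m(g^n(A))$ for all $n$. So $\mathfrak m(A)=1$.

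### Dense singular orbits

Fix $v$ and a disc $U$ from a countable base. Suppose the set $A\subset E$ of parameters for which the orbit of $v(\lambda)$ avoids $U$ has positive area. Choose a density point $\lambda_0$ of $A$ to which the preceding conclusions apply.

Along a subsequence of large cells containing $\lambda_0$, the sets $\xi_{n_k}(Q_k)$ contain a fixed disc. That disc contains a closed disc $B'$ which some $f_{\lambda_0}^i$ maps into $U$. The same is true of $f_\lambda^i$ for nearby $\lambda$. So $Q_k\cap\xi_{n_k}^{-1}(B')$ misses $A$ for large $k$. This set occupies a definite proportion of $Q_k$, a contradiction.

Thus almost every $\lambda\in E$ is stochastic. Sum (14) over the squares $Q_0$ meeting $D(0,r)$, and take $a$ close to $2/\operatorname{ord}f$. This proves Theorem A for one parameter. ∎

## 6. Proof of Theorem B for one parameter

Let $f\in\mathcal N_N$. Put $p=4/N$ and $\beta=1$, so that $W_\lambda(x)=1/d(x,\infty)$.

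### Heights

In a tract over $D(v,r_0)$, define the *height*
$$h(z)=\kappa_v^{-1}\log\frac{r_0}{|f(z)-v|}.$$
Put $h=0$ outside the tracts, and $h_\lambda=h\circ\Psi_\lambda^{-1}$. By (1), $h_\lambda$ is given by the same formula with $f_\lambda$ and $v(\lambda)$.

We use the classical asymptotics ([N]; see [CJK1, §2]). There are $N$ equally spaced critical rays. In a sector of opening almost $4\pi/N$ about each of them, a Möbius image of $f$ equals $e^{2i\zeta(z)}$. Here $\zeta(z)=(c+o(1))z^{N/2}$ is holomorphic, $cz^{N/2}>0$ on the ray, and the two adjacent asymptotic values correspond to $0$ and $\infty$.

It follows that
$$h(z)=|z|^{N/2}\big(A(\arg z)+o(1)\big).$$
Between consecutive critical directions $t_j,t_{j+1}$, the function $A(t)$ is a positive multiple of $\sin(N(t-t_j)/2)$. It also follows that $\rho_0(z)\gtrsim d(z,\infty)^{N/2+1}$. By Hölder continuity of $\Psi_\lambda^{\pm1}$,
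$$\log\frac1{\rho_\lambda(x)}\lesssim W_\lambda(x).\tag{16}$$

Fix $\sigma\in(0,1/2]$, and let $M$ be large in terms of $\sigma$. Rescaling $z$ by $M^{2/N}$ gives the following facts about spherical area, with constants independent of $\sigma$.

* The $e^{-M/2}$-neighbourhood $Y_1$ of $\{h\ge M/3\}$ has area $\lesssim M^{-p}$.
* The $e^{-M/2}$-neighbourhood $Y_2$ of $\{|h-M|\le2\sigma M\}$ has area $\lesssim\sigma M^{-p}$, provided $\sigma\le1/10$.
* Each tract contains a spherical disc of radius $\asymp M^{-p/2}$, near $\infty$, on whose double $h\ge4M$.

In a tract we have $\ell_\lambda(x)\lesssim|f_\lambda(x)-v(\lambda)|$. Otherwise Koebe's theorem would produce a preimage of $v(\lambda)$ in the tract. Hence $|\nabla h_\lambda|\lesssim1/\rho_\lambda$. Since $h_\mu=h_\lambda\circ\Psi_\lambda\Psi_\mu^{-1}$, the height $h_\mu(G_n(\mu,w))$ varies by $O(1)$ on the bidisc of any cell.

### The stopped tree

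Fix $v$. Declare a level $k$ cell *terminal* if
$$h_{\lambda_Q}(x_Q)>(1-\sigma)M\qquad\text{or}\qquad Z(Q)>(M+k)^3.$$
Continue all other cells.

In a bound step from a nonterminal cell, $r\gtrsim e^{-\kappa_{\tilde v}(1-\sigma)M}$. So an elementary chart is available, and it satisfies $|\operatorname{sl}H|/r\lesssim e^{(1-\sigma)M}$.

Every step therefore has $\eta'\gtrsim\theta\gtrsim(M+k)^{-3/2}$, which gives $|\partial_wG_{n_{k+1}}|\ge e^{(M+k+1)/2}$. By (7), the slope increment is at most
$$C_\delta e^{-(M+k)/2}+Ce^{-\sigma M-k}(M+k)^{3/2}.$$
These increments have small sum. So (R2), (8) and (9) hold, for a $\delta$ independent of $\sigma$. From now on implied constants may depend on this $\delta$.

Let $\tau(\lambda)\le\infty$ be the terminal level. By (9), termination through the condition on $Z$ has probability $O(M^{-2})$.

Set $Z_0=1$. By Lemma 5(b), for any Borel set $Y$,
$$\mathbb P(\tau\ge k,\ \xi_{n_k}\in Y)\lesssim\operatorname{area}(Y)\,\mathbb EZ_{k-1}.\tag{17}$$
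By (4) and (16),
$$\log\frac{|Q_{k-1}|}{|Q_k|}\le\log\frac1{\eta_{Q_k}}+O(1)\lesssim Z_k.\tag{18}$$

Let $(Q,n)$ be a large nonterminal cell of level $k$. Apply the covering property of $f$, aiming at the disc of height at least $4M$ in a tract of $v$ itself. We obtain $i\le i_0$ and a set $Q^\sharp\subset Q$ of relative area $\gtrsim M^{-p}$ such that
$$G_{n+i}(\lambda,w)\text{ lies in a tract of }v(\lambda)\text{ at height}\ge4M\quad\text{for }\lambda\in Q^\sharp,\ |w|\lesssim e^{-M}|Q|.\tag{19}$$
Here we used that replacing $f^i$ by $\Psi_\lambda^{-1}f_\lambda^i$, and varying $w$, moves the image by only $O(e^{-M})$.

Heights are bounded at times strictly inside a step, since the orbit is then near $X_\delta$ or $P$. At nonterminal cells they are at most $M+O(1)$. So $\lambda\in Q^\sharp$ forces $k<\tau(\lambda)\le k+i_0$. Each $\lambda$ therefore lies in at most $i_0$ of the sets $Q^\sharp$.

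### The case $N\le4$

Here $p\ge1$. Take $\sigma=1/2$ and $K=\lfloor cM\rfloor$. If $c$ is small and $C_*$ is large, then for each $k\le K$ each of the following events has probability at most $1/4$:

* $\tau\le K$, by (17) with $Y=Y_1$;
* $Z_k>C_*$, by (9);
* $\tau\ge k$ and $|Q_k|<e^{-M}|Q_0|$, by (18) and (9).

Consider the large nonterminal cells with $|Q|\ge e^{-M}|Q_0|$. The union of their sets $Q^\sharp$ thus has probability $\gtrsim KM^{-p}\asymp M^{1-p}$.

For $\lambda$ in this union, (19) shows that an iterate of $f_\lambda$ maps $D(v(\lambda),e^{-(\kappa_v+2)M})$ into the much smaller disc $D(v(\lambda),e^{-4\kappa_vM})$. So $f_\lambda$ has an attracting cycle, and it is not ergodic.

This proves part (2) and the lower bound in part (3). The upper bound in part (3) is Theorem A for $N\le3$, and is trivial for $N=4$.

### The case $N\ge5$

Here $p<1$. Put $T_K=\sum_{k=1}^K\mathbb P(\tau>k)$. By (8),
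$$\mathbb EZ_{k+1}\le\tfrac12\mathbb EZ_k+C\,\mathbb P(\tau>k),$$
so $\sum_{k\le K+1}\mathbb EZ_k\lesssim1+T_K$. For large $C_*$, Markov's inequality then gives
$$\sum_{k\le K}\mathbb P(\tau>k,\ Z_k\le C_*)\ge\tfrac12T_K-1.$$
The bounded overlap of the sets $Q^\sharp$ gives $M^{-p}(T_K/2-1)\lesssim1$. Hence $\tau<\infty$ almost surely, and
$$\sum_k\mathbb EZ_k\lesssim M^p,$$
with a constant independent of $\sigma$.

Let $\sigma\le1/10$. By (17) with $Y=Y_2$, the terminal height lies within $2\sigma M$ of $M$ with probability $O(\sigma)$. By (18), the event $|Q_\tau|<e^{-\sigma M/2}|Q_0|$ has probability $O(M^{p-1}/\sigma)$.

So outside a set of probability $O(\sigma)+o(1)$, every $v\in S$ satisfies
$$h_\lambda(\xi_{n_\tau}(\lambda))>(1+2\sigma)M,\qquad|Q_\tau|\ge e^{-\sigma M/2}|Q_0|.$$
For such $\lambda$ put $D_v=D(v(\lambda),e^{-\kappa_v(1+\sigma)M})$. Its radius is less than $|s_v||Q_\tau|$. Hence $f_\lambda^{n_\tau}(D_v)$ lies in a tract of some $\tilde v$, at height at least $(1+2\sigma)M-O(1)$. Its next image is compactly contained in $D_{\tilde v}$.

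The assignment $v\mapsto\tilde v$ is eventually periodic. By Schwarz's lemma, every singular value is attracted to an attracting cycle. Let $M\to\infty$ and then $\sigma\to0$. This proves part (1). ∎

## 7. Several parameters, and the corollary

The restriction of a nondegenerate family to almost every complex line through $0$ is nondegenerate. All the properties considered are Borel conditions on $\lambda$; the measure-theoretic ones can be expressed through $L^1$ limits of the iterates of $\mathcal L$ and their averages.

Integrate over lines in polar coordinates. Dominated convergence gives the density statements, and Fatou's lemma gives positive lower density for $N=4$. This completes Theorems A and B.

The *full family* of $f$ [EL] has as parameters the positions of all singular values and the images under $\Psi_\lambda$ of two regular points. Here $\Phi_\lambda$ is given by (1), and $\Psi_\lambda$ solves the Beltrami equation of $\Phi_\lambda\circ f$. This family contains $T\circ f$ for every Möbius map $T$ near the identity. If $f\in\mathcal N_N$ has $N$ distinct asymptotic values, the full family is an injective holomorphic $(N+2)$-parameter family in $\mathcal N_N$, and hence a local coordinate system.

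**Lemma 7.** *If $f$ is Misiurewicz and $P$ is finite, the full family is nondegenerate.*

*Proof.* Suppose $u_v\equiv0$. Then the orbit of $T(v)$ under $T\circ f$ satisfies one fixed preperiodicity relation for all $T$ near the identity.

Choose $z_0$ with $f(z_0)\ne v,\infty$ and $f'(z_0)\ne0$. Choose a finite $w_0\ne v,f(z_0)$, and put $T_1(w)=z_0+t/(w-w_0)$ with $t\neq0$ small. Then $T_1\circ f$ maps a small disc about $z_0$ injectively and compactly into itself. The point $T_1(v)$ lies in this disc and is not fixed. So it is not preperiodic.

Write $T_1=\exp A$, and put $T_s=\exp(sA)$ for $s\in\mathbb C$. By induction, each function $s\mapsto(T_s\circ f)^n(T_sv)$ is meromorphic outside a closed countable set that avoids $0$ and $1$. The complement of such a set is connected. So the relation continues from $s=0$ to $s=1$, a contradiction. ∎

*Proof of Corollary C.* Let $w_1,w_2$ solve $w''+z^{N-2}w=0$, with $(w,w')$ at the origin equal to $(0,1)$ and $(1,0)$ respectively. Then $g=w_1/w_2\in\mathcal N_N$ commutes with rotation by $2\pi/N$, and $g'(0)=1$.

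Adjacent tracts have different asymptotic values. So these values are $ae^{2\pi ik/N}$ for some $a\ne0,\infty$. Since $0$ is not a singular value, $g$ has a zero $z_1$ with $|z_1|>|a|$. The function $(z_1/a)g$ maps all its $N$ distinct asymptotic values to the repelling fixed point $0$. Parts (1) and (2) now follow from Lemma 7 and Theorems A and B.

For part (3), let $f_\lambda=\lambda\tan z$ and $\xi_n(\lambda)=f_\lambda^n(i\lambda)$. The bifurcation locus consists of the parameters having no neighbourhood on which all $\xi_n$ are finite and form a normal family.

For small $\lambda\ne0$, the orbit of $i\lambda$ is infinite and tends to $0$. By the continuation argument in Lemma 7, $i\lambda$ is nowhere persistently preperiodic or persistently a prepole.

Let $U$ be a small disc meeting the bifurcation locus, over which three repelling periodic points move holomorphically. Suppose no $\xi_n$ ever equals one of them in $U$. Then no $\xi_n$ has a pole in $U$, by Picard's theorem applied to $\xi_{n+1}$. Montel's theorem gives normality, a contradiction.

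Since $f_\lambda$ is odd, $U$ therefore contains a Misiurewicz parameter, and the family is nondegenerate there. The order is $1$, so §§4–5 give a subset of $U$ of positive area on which $f_\lambda$ is stochastic and $|\xi_{n_k}'(\lambda)|\to\infty$. This subset lies in the bifurcation locus. ∎
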